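# Hydrodynamic Limit for a Class of Interacting Relativistic Diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract:** *Angst and Franchi proved that one relativistic particle in a heat bath is Brownian on large scales. We treat a gas of such particles, at fixed positive density, coupled by finite range saturating forces. In every dimension, and in an explicit range of high temperature or low density, the empirical density converges to the solution of a nonlinear diffusion equation. Its conductivity is the normalised mean square displacement of the centre of mass. The noise acts on the momenta only, and no gradient condition is assumed. For the Dunkel–Hänggi bath, the conductivity per particle is strictly below the one-particle value, to which it tends at zero density.*

## 1 Introduction

Debbasch, Mallick and Rivet [DMR], then Dunkel and Hänggi [DH1], [DH2], proposed Langevin equations for a relativistic particle immersed in a heat bath. We call them ROUP and DH. Debbasch and Rivet [DR] predicted that an ordinary diffusion equation governs such a motion on large scales. Angst and Franchi [AF] proved it for one particle: in a class containing both models, the rescaled path converges to a Brownian motion of explicit variance $\Sigma_\beta^2$.

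This gives the hydrodynamic limit of an ideal gas. For interacting Newtonian Ornstein–Uhlenbeck particles, the limit was obtained by Olla and Varadhan [OV] and by Tremoulet [T]. Their systems are *gradient*: friction is proportional to velocity, so that momentum balance expresses the current through the pressure. This fails for DH. Interacting DH particles have been studied for a fixed number of particles [DNT].

The non-gradient method of Varadhan [V] and Quastel [Q] covers many lattice gases ([VY], [FGW]). In the continuum, [GGM] and [GMN] treat the diffusion matrix and equilibrium fluctuations of reversible systems with Poisson equilibrium. For non-reversible dynamics the method asks for a spectral gap and a sector condition, which a noise on the momenta alone does not provide. For this reason Olla and Sasada [OS] let the noise act on the positions too, in their work on equilibrium fluctuations of an anharmonic chain. Apart from harmonic chains, which allow explicit computations (see [Si]), we know of no diffusive limit out of equilibrium for a non-gradient Hamiltonian system with noise on the momenta only.

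We prove such a limit here. Section 2 describes the system $(\star)$ on a torus of side $L$, the hypotheses $(\mathcal H)$, the activity $Z(\rho)$ at density $\rho$, and an explicit threshold $\rho_*$, which goes to infinity with the temperature. Section 3 proves the two following results.

**Theorem 1** *Let $0<\rho<\rho_*$, and start $(\star)$ in grand canonical equilibrium with activity $Z(\rho)$. The limit*
$$\sigma(\rho):=\lim_{L,S\to\infty}\frac1{2d\,S\,L^d}\;\mathbb E\,\Big|\sum_i\int_0^S \dot x_i(s)\,ds\Big|^2$$
*exists, in whatever way $L$ and $S$ go to infinity.*

**Theorem 2** *Start $(\star)$ in local equilibrium with profile $\rho_0$, where $\sup\rho_0<\rho_*$. For every $t\ge0$, the measure $L^{-d}\sum_i\delta_{x_i(L^2t)/L}$ converges in probability to $\rho_t(y)\,dy$, where*
$$\partial_t\rho=\operatorname{div}\big(\sigma(\rho)\,\nabla\log Z(\rho)\big).$$

In Section 4 we show that $\sigma(\rho)/\rho\to\Sigma_\beta^2/2$ as $\rho\to0$, and that $\sigma(\rho)<\rho\,\Sigma_\beta^2/2$ for interacting DH particles. For ROUP the equation is $\partial_t\rho=\Delta P(\rho)$, with $P$ the pressure.

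There are two restrictions. The bound $\rho<\rho_*$ excludes phase transitions, as does the mixing assumption of [VY]. The energy per unit volume must be bounded: this admits the smooth Widom–Rowlinson fluid, but admits pair potentials only after a cut-off on crowded configurations.

The proof identifies the correction of order $1/L$ to local equilibrium as a closed and "harmonic" form on the infinite configuration space. An energy identity then shows that the density gradient determines the current. In this identity the Hamiltonian term cancels exactly, which replaces the sector condition.

Several tools are borrowed. Entropy production bounds come from [GPV], and the passage to the limit in the entropy balance is in the spirit of [FS]. Closed forms, and their localisation by conditional expectations, come from [V]. The mixed Fisher information is Villani's [Vi], and was used in hydrodynamics by Letizia and Olla [LO]. The two longer proofs are postponed to Sections 5 and 6.

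## 2 A class of interacting Minkowskian diffusions

### 2.1 The dynamics

We work in the rest frame of the bath, where the forces are instantaneous. Fix $d\ge1$ and an inverse temperature $\beta>0$. Set $\gamma(p)=\sqrt{1+|p|^2}$, and let $B_r$ be the open ball of radius $r$ about $0$. A configuration $X$ consists of $N$ particles $\xi_i=(x_i,p_i)\in(\mathbb R/L\mathbb Z)^d\times\mathbb R^d$, which solve
$$(\star)\qquad dx_i=v(p_i)\,dt,\qquad dp_i=-\nabla_{x_i}U\,dt+b(p_i)\,dt+\sqrt{2a(p_i)}\;d\mathcal B_i .$$
Here $v=\nabla K$, $b=\operatorname{div}a-\beta av$, and the $\mathcal B_i$ are independent Brownian motions. The main examples have $K=\gamma$, and
$$(ROUP)\quad a=\frac I\beta,\ \ b=-v;\qquad\qquad (DH)\quad a=\frac{I+p\otimes p}{\beta\gamma},\ \ b=\Big(\frac d{\beta\gamma}-1\Big)p .$$
The second differs from the Itô version in [AF] by the term $\operatorname{div}a$. It is the version whose equilibrium is Jüttner's law, as in [DNT]. Our standing hypotheses $(\mathcal H)$ are as follows.

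$(\mathcal H_1)$ $K$ is smooth and radial, its derivatives of order $\ge2$ are bounded, and $\nabla^2K\ge c\gamma^{-3}I$. The matrix $a$ is positive definite, with $a(Op)=Oa(p)O^{-1}$ for $O\in O(d)$. Both $\sqrt a$ and $b$ are smooth, with bounded derivatives of order $\ge1$.

$(\mathcal H_2)$ Either $a\ge cI$, or $(K,a)$ is the pair (DH).

$(\mathcal H_3)$ $U(\eta)=\int\Phi(\eta-y)\,dy$, where $\eta-y$ is the translated configuration. The function $\Phi$ is smooth, $O(d)$-invariant, depends only on the positions lying in $B_{R/2}$, and $\Phi(\emptyset)=0$. Its value, the Euclidean norm of its gradient and the operator norm of its Hessian are bounded, uniformly in the number of particles.

Consequently $|\nabla_{x_i}U|$ and the operator norm of $\nabla^2U$ are uniformly bounded.

The smooth Widom–Rowlinson fluid has $\Phi=1-\exp(-\sum_j\phi(x_j))$, with $0\le\phi\in C_c^\infty$ radial. It satisfies $(\mathcal H_3)$ because $|\nabla\phi|^2\le C\phi$. So does the energy density of any smooth radial pair potential of finite range, multiplied by a cut-off function of $\sum_j\phi(x_j)$, where $\phi=1$ on a large enough ball.

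Let $m(dp)$ be the probability measure proportional to $e^{-\beta K}dp$, and $d\xi=dx\,m(dp)$. The measure $\lambda=e^{-\beta U}\prod d\xi_i/N!$ is invariant. Fix a radial $\chi\in C_c^\infty$, with $\chi\ge0$ and $\int\chi\,dm=1$. Log-concave probability measures satisfy the $L^1$ and $L^2$ Poincaré inequalities [B], so that
$$\int\Big|h-\int h\chi\,dm\Big|^r dm\le C\int|\nabla h|^r\,dm,\qquad r=1,2.\tag1$$

### 2.2 Gibbs states

A function of a configuration is *local* if it depends only on the particles located in a bounded set. Put $\kappa(x,\eta)=e^{-\beta[U(\eta+\xi)-U(\eta)]}$ for $\xi=(x,p)$. It depends only on the positions within distance $R$ of $x$. Choose $k\ge1$ and $\alpha>0$ such that
$$k^{-1}\le\kappa\le k,\qquad |B_R|\,|\kappa(x,\eta+\xi')-\kappa(x,\eta)|\le\alpha,$$
and set
$$z_*=\frac1{8k^2\alpha},\qquad\rho_*=\frac{z_*}k .$$
As $\beta\to0$, one can take $k-1$ and $\alpha$ of order $\beta$, so that $\rho_*\to\infty$.

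Gibbs states with activity $z$ are characterised ([NZ]) by
$$\mathbb E\sum_{\xi\in\eta}G(\xi,\eta\setminus\xi)=z\,\mathbb E\int G(\xi,\eta)\,\kappa(x,\eta)\,d\xi,\qquad G\ge0 .\tag2$$
The next lemma is Dobrushin's contraction argument. For pair potentials see [W], [BCDP].

**Lemma 1** *Let $z\le z_*$.*

*(i) On the torus, and in any region $\Lambda\subset\mathbb R^d$ with any boundary condition, there is a unique Gibbs state. For bounded local $G$ it satisfies*
$$\operatorname{Var}G\le2kz\int_{x\in\Lambda}\mathbb E\,|G(\eta+\xi)-G(\eta)|^2\,d\xi .$$

*(ii) Given the outside of a ball $B$ and the number $n\le2kz_*|B|$ of particles in $B$, we have $\operatorname{Var}G\le2\sum_{i\le n}\mathbb E\operatorname{Var}_iG$. Here $\operatorname{Var}_i$ is the variance given all particles but the $i$-th.*

*Proof* (i) Take first $\Lambda$ bounded, or the torus. The Gibbs measure is reversible for the process with death rate $1$ and birth rate $z\kappa\,d\xi$. Couple two copies so that common particles die together and births are shared as far as possible. A discrepancy dies at rate $1$. It creates others, within distance $R$, at rate at most $z\alpha\le1/8$. Hence the semigroup satisfies $\operatorname{Var}(P_tG)=O(e^{-t})$ for bounded $G$, and its spectral gap is at least $1/2$. This gives the inequality.

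For unbounded $\Lambda$, run the coupling in $\Lambda\cap B_\ell$, with two boundary conditions which agree in $B_\ell$. Give weight $e^{-|x|/R}$ to a discrepancy at $x$. Since $e/8<1/2$, the mean total weight at equilibrium is $O(\ell^de^{-\ell/R})$. So the finite volume measures have a single limit, which inherits the inequality.

(ii) Resample each particle at rate $1$ from its conditional law. Moving one other particle changes this law by at most $2\alpha k/|B|\le1/(2n)$ in total variation. The same coupling gives a gap of at least $1/2$. $\diamond$

**Lemma 2** *There is a convex function $\Pi$ such that, for continuous $\mu$ on the unit torus $\mathbb T^d$,*
$$L^{-d}\log\sum_N\int e^{\sum_i\mu(x_i/L)}\,d\lambda\longrightarrow\int\Pi(\mu(y))\,dy .\tag3$$
*Its Legendre transform $\mathfrak f$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$. The function $Z=e^{\mathfrak f'}$ is nondecreasing, Lipschitz, bi-Lipschitz on $[0,\rho_*]$, and $\rho/k\le Z(\rho)\le k\rho$. Every stationary Gibbs state with density $\rho$ has activity $Z(\rho)$.*

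*Proof* As $\Phi$ is bounded, a boundary condition changes the energy in a cube by at most a constant times its surface. Cutting into cubes gives (3). It also gives, for a Gibbs state with activity $e^\mu$ and large cubes $\Lambda$,
$$|\Lambda|^{-1}\log\mathbb E\,e^{sN_\Lambda}\longrightarrow\Pi(\mu+s)-\Pi(\mu).$$
By Jensen's inequality, the density of a stationary state is a subgradient of $\Pi$ at $\mu$.

On the torus, the mean density $\rho_L(z)$ lies in $[z/k,kz]$ by (2), and $z\rho_L'(z)=L^{-d}\operatorname{Var}N$. Take $cL^d$ unit cubes at mutual distance more than $R$. Given their complement, they are independent, and their laws are bounded below by a constant times the Poisson law of activity $z$. Hence $\rho_L'\ge c$. By Lemma 1, $\rho_L'\le2k$ for $z\le z_*$. Let $L\to\infty$. $\diamond$

For $0<\rho<\rho_*$, let $\nu_\rho$ be the Gibbs state with activity $Z(\rho)<z_*$. Being unique, it is stationary, ergodic and $O(d)$-invariant. Its density is $\rho$.

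### 2.3 Initial laws

Write $y_i=x_i/L$, $\rho^L=L^{-d}\sum_i\delta_{y_i}$, $\gamma_i=\gamma(p_i)$, $a_i=a(p_i)$, and $\operatorname{Ent}f=\int f\log f\,d\lambda$. A family of laws $f\lambda$, with $N=N_L$, *has profile* $\rho$ if
$$\rho^L\to\rho(y)\,dy\ \text{ in probability},\qquad L^{-d}\operatorname{Ent}f\to\int\mathfrak f(\rho)\,dy .$$
It is *regular* if each $f$ is symmetric, bounded above and away from $0$, smooth with bounded derivatives, and
$$\sum_i\int\big(|\nabla_{x_i}f|^2+\gamma_i^2|\nabla_{p_i}f|^2\big)f^{-1}d\lambda=O(L^d).$$

Local Gibbs laws are examples. Take $f\propto\exp\sum_i\mu_0(y_i)$, with $\mu_0$ smooth and $e^{\mu_0}<Z(\rho_*)$. Take for $N$ a most likely value in the corresponding grand canonical law. It has probability at least $cL^{-d}$, while by (3) $\rho^L$ concentrates exponentially at $\Pi'(\mu_0)$. So this family is regular, with profile $\Pi'(\mu_0)$.

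Replacing $(K,\Phi,a)$ by $(\beta K,\beta\Phi,\beta a)$ and $\beta$ by $1$ only speeds up time by the factor $\beta$. **We therefore take $\beta=1$ in the proofs.** The pair (DH) then reads $K=\beta\gamma$, $a=(I+p\otimes p)/\gamma$, with $\beta$ a mere parameter.

## 3 Asymptotic behaviour of the empirical density

### 3.1 Harmonic forms

Let $\nu$ be a stationary Gibbs state with activity $z$ and density $\rho>0$. For a particle $\xi_i$ of $\eta$, let $\eta^i=(\eta\setminus\xi_i)-x_i$. For a function $\omega(p,\eta)$, set
$$\omega_i=\omega(p_i,\eta^i),\qquad\langle\omega\rangle=z\iint\omega(p,\eta)\,\kappa(0,\eta)\,m(dp)\,\nu(d\eta).$$
By (2), $\mathbb E_\nu\sum_{x_i\in B}\omega_i=|B|\langle\omega\rangle$.

A *test function* is a bounded local $F$, Lipschitz on $(\mathbb R^d\times\mathbb R^d)^n$ for each number $n$ of particles, such that $|\nabla_{\xi_i}F|\le C$, and $\nabla_{p_i}F=0$ for $|p_i|>C$. For $\omega_i=(q_i,w_i)\in\mathbb R^d\times\mathbb R^d$, put
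$$\mathfrak B(\omega,F)=\sum_i\big[w_i\cdot\nabla_{x_i}F-(q_i+a_iw_i)\cdot\nabla_{p_i}F\big].$$

**Definition** *A harmonic form for $\nu$ is a function $\omega=(q,w)$ with $\|\omega\|^2:=\langle\gamma^{-12}|q|^2+|w|^2+aw\cdot w\rangle<\infty$, such that:*

*(C) for all integers $\ell,n$ and almost every configuration outside $B_\ell$, the form $\sum_{i\le n}(q_i\cdot dx_i+w_i\cdot dp_i)$ is closed on $(B_\ell\times\mathbb R^d)^n$, in the sense of distributions;*

*(D) $\mathbb E_\nu\,\mathfrak B(\omega,F)=0$ for every test function $F$.*

Its *slope*, *current* and *dissipation* are
$$e(\omega)=\iint\chi\,q\,dm\,d\nu,\qquad j(\omega)=\langle w\rangle,\qquad\mathcal E(\omega)=\langle aw\cdot w\rangle .$$
Note that $\rho|e|^2+|j|^2/\rho\le C\|\omega\|^2$. The following is the key step, proved in Section 5.

**Proposition 1** *If $0<\rho<\rho_*$, every harmonic form for $\nu_\rho$ satisfies $\mathcal E=-e\cdot j$.*

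### 3.2 Entropy and Fisher information

Let $\mathcal L$ be the generator of $(\star)$, and $\mathcal S=a:\nabla^2+b\cdot\nabla$. The density $f_s$ at time $s$ solves $\partial_sf=\mathcal L^*f$, where
$$\mathcal L^*=\sum_i\big(-v(p_i)\cdot\nabla_{x_i}+\nabla_{x_i}U\cdot\nabla_{p_i}+\mathcal S_i\big).$$
This operator generates a diffusion whose coefficients have bounded derivatives. So, for regular data, $f_s$ stays bounded below and smooth with bounded derivatives. This justifies the integrations by parts below. With $\omega_i=(q_i,w_i)=\nabla_{\xi_i}\log f_s$, we get for Lipschitz $G$:
$$\frac d{ds}\mathbb E\,G=\mathbb E\,\mathfrak B(\omega,G),\qquad\frac d{ds}\operatorname{Ent}f_s=-D,\qquad D:=\mathbb E\sum_ia_iw_i\cdot w_i .\tag4$$
The following is proved in Section 6.

**Proposition 2** *With $C$ independent of $N,L,S$,*
$$\int_0^S\mathbb E\sum_i\big(\gamma_i^{-12}|q_i|^2+|w_i|^2\big)ds\le C\int_0^SD\,ds+C\,\mathbb E\sum_i\big(|q_i|^2+\gamma_i^2|w_i|^2\big)\Big|_{s=0}.$$
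*The same holds in the linearised setting: $\mathbb E$ is the equilibrium expectation, and $\omega_i=\nabla_{\xi_i}W_s$, where $\partial_sW=\mathcal L^*W$ and $W$ has bounded periodic derivatives of order $\ge1$.*

### 3.3 Local equilibrium

Fix regular initial laws with a bounded profile $\rho_0\not\equiv0$, and $T>0$. Let $\mathbf E$ be the expectation when $t$ is uniform on $[0,T]$ and $X$ has law $f_{L^2t}\lambda$. Since $|\operatorname{Ent}f_s|\le CL^d$, Proposition 2 gives
$$\mathbf E\,L^{-d}\sum_i\big(\gamma_i^{-12}|Lq_i|^2+|Lw_i|^2+a_iLw_i\cdot Lw_i\big)\le C .\tag5$$

The measures $\rho^L$ lie in a compact set $\mathcal M$ of measures whose mass is bounded above and below. Call $\Theta\in C(\mathcal M)$ *smooth* if it has a first variation $\Theta'(\rho)\in C^1(\mathbb T^d)$, continuous in $\rho$. Then $\nabla_{x_i}\Theta(\rho^L)=L^{-d-1}\nabla\Theta'(\rho^L)(y_i)$, and by (4), at time $L^2t$,
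$$\frac d{dt}\mathbb E\,\Theta(\rho^L)=\mathbb E\,L^{-d}\sum_iLw_i\cdot\nabla\Theta'(\rho^L)(y_i).\tag6$$
By (5), the functions $t\mapsto\mathbb E\,\Theta(\rho^L)$ are equicontinuous. So, along a subsequence, the law of $\rho^L$ at time $L^2t$ has a limit $Q_t$ for every $t\le T$.

Apply the entropy inequality to $\max_{l\le n}\big[\sum_i\mu_l(y_i)-L^d\int\Pi(\mu_l)\big]$, use (3), and let $(\mu_l)$ exhaust a dense set of continuous functions. This yields
$$\liminf L^{-d}\operatorname{Ent}f_{L^2t}\ge\iint\mathfrak f(\rho(y))\,dy\,Q_t(d\rho).\tag7$$
In particular $Q_t$ is carried by absolutely continuous measures, since $\mathfrak f$ is superlinear. Set $\mathbf n=dt\,Q_t(d\rho)\,dy$.

The law of $X$ has entropy $O(L^d)$ relative to the Poisson process $\mathcal P$ of intensity $d\xi$. Let $x$ be uniform on the torus. By superadditivity and convexity, the law of $X-x$, restricted to any fixed window, has bounded entropy relative to $\mathcal P$. Hence:

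(UI) *the densities of these restricted laws, and the numbers of particles in the window, are uniformly integrable.*

**Proposition 3** *Along a subsequence, the measures $M_L=\mathbf E\,L^{-d}\sum_i\delta_{(t,\rho^L,y_i,p_i,X^i)}$ converge weakly to*
$$M=T^{-1}\,\mathbf n(dt,d\rho,dy)\;Z(\rho(y))\,\kappa(0,\eta)\,m(dp)\,\nu_{t,\rho,y}(d\eta),$$
*where $\nu_{t,\rho,y}$ is a stationary Gibbs state with density $\rho(y)$.*

*Proof* By (UI), the random measures $\mathbf R^L=L^{-d}\int\delta_{(x/L,X-x)}\,dx$ are tight. A limit has the form $\mathbf R=dy\,R_y$, with $R_y$ stationary.

Let $\varphi(y)$ be continuous, and let $A(p,\eta)$ be bounded, continuous and local. Put
$$Y^L=L^{-d}\sum_i\varphi(y_i)A(p_i,X^i),\qquad\hat A(\eta)=\sum_i\theta(x_i)A(p_i,\eta^i),$$
where $\theta\in C_c$ has integral $1$. Then $Y^L=\mathbf R^L(\varphi\hat A)+o(1)$. By (UI), $Y^L$ converges, jointly with $\mathbf R^L$, to $\int\varphi\,R_y(\hat A)\,dy$. Taking $A=1$ shows that $\rho(y)$ is the density of $R_y$.

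Let $X'$ be $X$ without its first particle. Given $(t,X')$, the law of $(y_1,p_1)$ can be written
$$(L^d/N)\,\kappa(Ly,X')\,\zeta(y,p)\,dy\,m(dp),$$
with $\zeta$ proportional to $f_{L^2t}(Ly,p,X')$. Thus $\nabla_y\zeta=Lq_1\zeta$ and $\nabla_p\zeta=w_1\zeta$. Let $\bar\zeta(y)=\int\zeta\chi\,dm$. From $\kappa\ge1/k$, (1) and (5) we get
$$\int\bar\zeta\,dy\le C,\qquad\mathbf E\int|\nabla\bar\zeta|\,dy\le C,\qquad\mathbf E\iint|\zeta-\bar\zeta|\,dm\,dy\le C/L .$$
So $\bar\zeta$ is tight in $L^1(\mathbb T^d)$, and we may assume that it converges jointly with $(t,\mathbf R^L)$.

Let $G$ be a bounded Lipschitz function of $t$ and of finitely many integrals of bounded continuous local functions against $\mathbf R^L$. Removing one particle changes $G$ by $O(L^{-d})$. By symmetry, with $\bar A=\kappa(0,\cdot)\int A\,dm$,
$$\mathbf E[G\,Y^L]=\mathbf E\Big[G\int\varphi(y)\,\bar\zeta(y)\,\bar A(X'-Ly)\,dy\Big]+o(1).$$
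Since $\bar\zeta$ converges strongly, we can pass to the limit. Almost surely, for almost every $y$,
$$R_y(\hat A)=z(y)\,R_y(\bar A),\qquad z(y)=\mathbf E[\bar\zeta(y)\mid t,\mathbf R].$$
For a stationary law this is (2). So $R_y$ is a Gibbs state, and $z(y)=Z(\rho(y))$ by Lemma 2. As (2) is linear in the law, $\nu_{t,\rho,y}=\mathbf E[R_y\mid t,\rho]$ has the required properties. $\diamond$

### 3.4 The correction of order $1/L$

We use a standard fact ([AGS], Theorem 5.4.4). If $M_L\to M$ weakly and $u_L$ is bounded in $L^2(M_L)$, then along a subsequence $u_LM_L\to uM$ for some $u\in L^2(M)$, and the $L^2$ norm on any open set is lower semicontinuous.

By (5), the vectors $L\omega_i$ thus have a limit $\omega=\omega_{t,\rho,y}(p,\eta)$, with $\int\|\omega\|^2d\mathbf n<\infty$. We set $e=j=0$ and $\mathcal E=0$ where $\rho(y)=0$. Explicitly,
$$\mathbf E\,L^{-d}\sum_iG(t,\rho^L,y_i)\,A(p_i,X^i)\cdot L\omega_i\longrightarrow T^{-1}\int G\,\langle A\cdot\omega\rangle\,d\mathbf n .\tag8$$
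Here $G$ is continuous, $A$ is bounded and local, and the component of $A$ which multiplies $q$ vanishes for large $p$. The function $A$ need only be measurable: approximate it in $L^1(m\otimes\mathcal P)$ by continuous ones, and use (UI), (5) and the Cauchy–Schwarz inequality.

**Proposition 4** *For $\mathbf n$-almost every $(t,\rho,y)$ with $\rho(y)>0$, $\omega$ is a harmonic form for $\nu_{t,\rho,y}$. For almost every $(t,\rho)$, the function $z=Z(\rho(\cdot))$ is in $W^{1,1}$, with $\nabla z=z\,e$. For every $t\le T$ and smooth $\Theta$,*
$$\int\Theta\,dQ_t-\Theta(\rho_0)=\int_{[0,t]}j\cdot\nabla\Theta'(\rho)\,d\mathbf n,\tag9$$
$$\limsup L^{-d}\operatorname{Ent}f_{L^2t}+\int_{[0,t]}\mathcal E\,d\mathbf n\le\int\mathfrak f(\rho_0)\,dy.\tag{10}$$

*Proof* Formulas (9) and (10) are the limits of (6) and of the entropy balance in (4). For the rest, take $G=\varphi_0(t)\Theta(\rho)\varphi(y)$ with smooth factors, $\varphi_0$ vanishing at $0$ and $T$.

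*Property (D).* Apply (4) to $\hat F=L^{-d}\int G(t,\rho^L,x/L)F(X-x)\,dx$, and integrate in time. This gives $\mathbf E\,\mathfrak B(L\omega,\hat F)=O(1/L)$. The terms in which $\Theta$ is differentiated are $O(1/L)$ too. By (8) and (2), the others converge to $T^{-1}\int G\,\mathbb E_\nu\mathfrak B(\omega,F)\,d\mathbf n$.

So (D) holds almost everywhere for each $F$. Countably many $F$ suffice, since test functions with a given window and given bounds are separable for convergence in measure of their gradients.

*Property (C).* Let $\Psi\in C_c^\infty((B_\ell\times\mathbb R^d)^n)$, and let $u,u'$ be two of its scalar coordinates. Let $Y$ be a bounded local function of the outside configuration $\eta_{\rm out}$. Consider
$$Y\,1_{\{N_{B_\ell}=n\}}\;e^{U(\eta)-U(\eta_{\rm out})+\sum_{i\le n}K(p_i)}\sum_{\rm labellings}\big(\omega_u\,\partial_{u'}\Psi-\omega_{u'}\,\partial_u\Psi\big).$$
The exponential turns $\lambda$ into Lebesgue measure in the $n$ particles. So at finite $L$ this quantity has mean zero, by symmetry of the second derivatives of $f$.

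Multiply it by $LG$ and average over translations. The mean is now $O(L^{-d})$, the error coming from $\nabla_{x_i}\Theta$. Passing to the limit by (8), for countably many $\Psi$ and $Y$, gives (C).

*The slope.* Since $e^{-U}/\kappa(0,X^i)$ does not depend on $x_i$,
$$\mathbf E\,L^{-d}\sum_i\frac{\chi(p_i)}{\kappa(0,X^i)}\,\big(G\,Lq_i+\nabla_yG\big)(t,\rho^L,y_i)=O(L^{-d}).$$
In the limit, $\int z\,(G\,e+\nabla_yG)\,d\mathbf n=0$. $\diamond$

### 3.5 The conductivity

We now prove Theorem 1, together with the following complement.

**Corollary 1** *If $0<\rho<\rho_*$, every harmonic form for $\nu_\rho$ satisfies $j=-\sigma(\rho)\,e$.*

*Proof* Let $\mathbb E$ be the grand canonical expectation on the torus. Fix a unit vector $e$, and set
$$J=\sum_ie\cdot v(p_i),\qquad V_s=-\int_0^s\exp(u\mathcal L^*)J\,du,\qquad W_s=\sum_ie\cdot x_i+V_s .$$
Then $\partial_sW=\mathcal L^*W$ and $\mathbb EV_s=0$. With $\omega_i=\nabla_{\xi_i}W_s$, integration by parts gives
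$$\frac d{ds}\mathbb E[GV_s]=\mathbb E\,\mathfrak B(\omega,G),\qquad\frac12\frac d{ds}\mathbb EV_s^2=-D-\mathbb E\sum_ie\cdot w_i .\tag{11}$$
The last term is at most $C\sqrt{DL^d}$ in absolute value, because $a^{-1}\in L^1(m)$. Hence
$$\mathbb EV_S^2+\int_0^SD\,ds\le CSL^d.\tag{12}$$
By stationarity,
$$\frac1{2SL^d}\,\mathbb E\Big(\int_0^SJ\,ds\Big)^2=-\frac1{SL^d}\int_0^S\mathbb E[JV_s]\,ds=-\frac1{SL^d}\int_0^S\mathbb E\sum_ie\cdot w_i\,ds .\tag{13}$$

Let $L,S\to\infty$, with $s$ uniform on $[0,S]$. The local law converges to $\nu_\rho$, since any limit point satisfies (2). Apply Proposition 2 for each $N$ and average over $N$. With (12), it gives a subsequential limit $\omega$ of the $\omega_i$, as in Section 3.4.

This limit satisfies (C), as before. Its slope is $e$, since $\mathbb E\sum_i\chi(p_i)\nabla_{x_i}V_s/\kappa(0,X^i)=0$.

For (D), take $G=\int F(X-x)\,dx$ in (11). By Lemma 1, $\operatorname{Var}G\le CL^d$. So $|\mathbb E[GV_S]|\le CL^d\sqrt S=o(SL^d)$, which gives (D).

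Thus harmonic forms exist with every slope. They form a vector space, and by Proposition 1 a zero slope forces $w=0$. So $j$ is a linear function of $e$. It commutes with $O(d)$, whence $j=-\sigma e$ for a number $\sigma=\sigma(\rho)$.

Finally, every limit point of (13) equals $-e\cdot j=\sigma$. Summing over an orthonormal basis proves Theorem 1. $\diamond$

As a pointwise limit of continuous functions, $\sigma$ is Borel. By Proposition 5 below, $\sigma(\rho)/\rho$ lies between two positive constants. Hence
$$\Psi(\rho)=\int_0^\rho\sigma\,Z'/Z$$
is increasing and bi-Lipschitz on $[0,\rho_*)$. For such a function, $\partial_t\rho=\Delta\Psi(\rho)$ has a unique bounded weak solution with datum $\rho_0$, and it takes values in $[0,\sup\rho_0]$ (see [Va]).

### 3.6 Main result

**Theorem 2** *Assume $(\mathcal H)$. Start $(\star)$ from regular laws with profile $\rho_0\not\equiv0$, where $\sup\rho_0<\rho_*$. Then for every $t\ge0$ the laws at time $L^2t$ have profile $\rho_t$, the weak solution of*
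$$\partial_t\rho=\Delta\Psi(\rho)=\operatorname{div}\big(\sigma(\rho)\nabla\log Z(\rho)\big),\qquad\rho|_{t=0}=\rho_0 .$$

*Proof* Corollary 1 says nothing above $\rho_*$, so we must first show that such densities do not occur. Let $\rho_1=\sup\rho_0$. Let $\mathfrak f_1$ be the $C^1$ function equal to $\mathfrak f$ on $[0,\rho_1]$ and affine beyond. Then $\mathfrak f>\mathfrak f_1$ on $(\rho_1,\infty)$.

*Step 1: a chain rule.* We claim that
$$\iint\mathfrak f_1(\rho)\,dy\,dQ_t-\int\mathfrak f(\rho_0)\,dy=\int_{[0,t]}1_{\{\rho(y)<\rho_1\}}\;j\cdot e\;d\mathbf n .\tag{14}$$
Write $u^\varepsilon$ for the convolution of a periodic $u$ with the probability density proportional to $\exp(-\sqrt{1+|y/\varepsilon|^2})$. Apply (9) to $\Theta(\rho)=\int\mathfrak f_1(\rho^\varepsilon)$. The right-hand side is
$$\int_{[0,t]}\frac{j^\varepsilon}{\sqrt{\rho^\varepsilon}}\cdot\nabla g(\rho^\varepsilon)\,d\mathbf n,\qquad g(r)=\int_0^{r\wedge\rho_1}\sqrt u\;\mathfrak f''(u)\,du .$$
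The first factor tends to $j/\sqrt\rho$ in $L^2(\mathbf n)$. Indeed it converges almost everywhere, and its square is dominated by $(|j|^2/\rho)^\varepsilon$, which converges in $L^1$.

For the second factor, take a point $y$ where $r:=\rho^\varepsilon(y)\le\rho_1$. By Lemma 2, $|u-r|\le C|Z(u)-Z(r)|$ for all $u\ge0$. Since $(\rho-r)^\varepsilon(y)=0$, we have at $y$, for either sign,
$$\varepsilon|\nabla\rho^\varepsilon|\le|\rho-r|^\varepsilon=2\big((\rho-r)_\pm\big)^\varepsilon\le C\big((z-Z(r))_\pm\big)^\varepsilon .$$
For one of the signs, $(z-Z(r))_\pm\le|z-z^\varepsilon(y)|$. The $L^1$ Poincaré inequality for the log-concave kernel then gives
$$|\nabla\rho^\varepsilon|\le C|\nabla z|^\varepsilon\le C\sqrt{\rho^\varepsilon\,(z|e|^2)^\varepsilon}.$$
As $\mathfrak f''(u)\le C/u$, the gradient $\nabla g(\rho^\varepsilon)$ is bounded in $L^2(\mathbf n)$. It therefore converges weakly to $\nabla g(\rho)$, which equals $1_{\{\rho<\rho_1\}}\sqrt\rho\,e$ on $\{\rho>0\}$. This proves (14).

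*Step 2: the maximum principle.* By Proposition 1, $j\cdot e=-\mathcal E$ where $\rho(y)<\rho_1$. Combining (7), (10) and (14), we obtain
$$\iint(\mathfrak f-\mathfrak f_1)(\rho)\,dy\,dQ_t+\int_{[0,t]}1_{\{\rho(y)\ge\rho_1\}}\,\mathcal E\,d\mathbf n\le0 .$$
So $\rho\le\rho_1$, $Q_t$-almost surely. Moreover (7) and (10) are equalities, so that $L^{-d}\operatorname{Ent}f_{L^2t}\to\iint\mathfrak f(\rho)\,dy\,dQ_t$.

*Step 3: identification.* Corollary 1 now gives $j=-\sigma(\rho)\nabla z/z=-\nabla\Psi(\rho)$. Apply (9) to the squared $H^{-1}$ distance between $\rho$ and $\rho_t$, truncated to finitely many Fourier modes. This is a polynomial in the Fourier coefficients of $\rho$, with coefficients Lipschitz in $t$. Removing the truncation, we get
$$\int\|\rho-\rho_t\|_{H^{-1}}^2\,dQ_t=-2\int_0^t\!\!\iint(\rho-\rho_s)\big(\Psi(\rho)-\Psi(\rho_s)\big)\,dy\,dQ_s\,ds\le0 .$$
Hence $Q_t=\delta_{\rho_t}$, whatever the subsequence. $\diamond$

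## 4 Behaviour of the conductivity

Let $\psi$ solve the one-particle equation $-\mathcal S\psi=e\cdot v$, for a unit vector $e$. Then $\Sigma_\beta^2=2\int\psi\,e\cdot v\,dm$ is the limiting variance of [AF]. Put $\bar a=\int ae\cdot e\,dm$.

**Proposition 5** *For $0<\rho<\rho_*$,*
$$\frac\rho{\beta^2\bar a}\le\sigma(\rho)\le\frac{\rho\,\Sigma_\beta^2}2,\qquad\sigma(\rho)=\frac{\rho\,\Sigma_\beta^2}2+O(\rho^{3/2}).$$
*If $b$ is proportional to $v$, the two bounds coincide. Otherwise the upper bound is strict, unless all forces vanish.*

Thus $\sigma=\rho/\beta$ for ROUP, and $\Psi$ is the pressure. For DH the inequality is strict. A lattice analogue of this dichotomy is in [Sa].

*Proof* We keep the notation of Section 3.5, and set $D_1=\Sigma_\beta^2/2$.

For $N=1$, Proposition 2 and (12) show that the time averages of $-V_s$ have a weak limit in the space of $h$ with $\int(|\nabla h|^2+a\nabla h\cdot\nabla h)\,dm<\infty$. This limit is $\psi$. It satisfies $\int a\nabla\psi\cdot\nabla h\,dm=\int e\cdot\nabla h\,dm$ for all such $h$. By symmetry $\psi$ is odd and $\int\nabla\psi\,dm=D_1e$.

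*Upper bound.* Take a harmonic form of slope $e$. By (C), $w$ is a gradient in $p$. Therefore
$$\langle a(w+\nabla\psi)\cdot(w+\nabla\psi)\rangle=\sigma+2e\cdot j+\rho D_1=\rho D_1-\sigma .\tag{15}$$

*Lower bound.* Write $\{u\}=(SL^d)^{-1}\int_0^S\mathbb E\sum_iu_i\,ds$. By (11) and (13), $\{e\cdot w\}\to-\sigma$ and $\limsup\{aw\cdot w\}\le\sigma$. By translation invariance, $\sum_i\nabla_{x_i}V_s=0$.

Take $G=\sum_ie\cdot p_i$ in (11). By (12), $\{e\cdot aw\}\to-\rho$. The Cauchy–Schwarz inequality gives $\rho^2\le\rho\,\bar a\,\sigma$.

*Low density.* Take $G=\sum_i\psi(p_i)$ in (11). Then $\{q\cdot\nabla\psi\}\to\sigma$, whence
$$\sigma-\rho D_1=\lim\{\nabla_xV\cdot(\nabla\psi-D_1e)\}=\lim\{V\,\nabla_xU\cdot(\nabla\psi-D_1e)\}.$$
The last factor is centred in $p_i$. By (1), the expression is at most $C\sqrt{\{|\nabla_xU|^2\}\{|w|^2\}}$ in absolute value. An isolated particle feels no force, so $\{|\nabla_xU|^2\}\le C\rho^2$. By Proposition 2, $\limsup\{|w|^2\}\le C\sigma\le C\rho$.

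*Equality.* If $b=-cv$, then $\psi=e\cdot p/c$ and $D_1=1/\bar a$. Otherwise the even function $\nabla\psi$ is not constant. So there is an even $g\in C_c^\infty$ with $\int g\,dm=0$ and $u:=\int g\nabla\psi\,dm\ne0$.

Suppose that $\sigma=\rho D_1$. By (15), $w=-\nabla\psi(p)$, and then by (C), $q$ does not depend on $p$. Apply (D) to $F=\sum_ig(p_i)A(x_i,\eta\setminus\xi_i)$, where $A$ depends on positions only. As $\int g\,dm$ and $\int\nabla g\,dm$ vanish, what remains is $\mathbb E\int\kappa\,u\cdot\nabla_xA\,dx=0$.

Take for $A$ the function $u\cdot\nabla_x\kappa$, multiplied by smooth cut-offs in $x$ and in the number of nearby particles. Integrating by parts gives $u\cdot\nabla_x\kappa\equiv0$. Sending $x$ to infinity in the direction $u$, for finite $\eta$, shows that $\kappa$ is constant. So all forces vanish. $\diamond$

## 5 Proof of Proposition 1

Let $\omega$ be harmonic for $\nu=\nu_\rho$, with slope $e$, and set $\omega'=(q-e,w)$. Formally, the identity comes from (D) by taking for $F$ a primitive of $\omega'$. We build a local substitute for this primitive.

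Let $\ell$ be a large integer. Put $B=B_{3\ell}$, $n_*=kz_*|B|$ and $\mathcal O=\{N_B\le2n_*\}$. For $r\le3\ell$, let $\mathbb E_r$ be the conditional expectation given the particles in $B_r$.

By (2), factorial moments of particle numbers are bounded by those of a Poisson process of intensity $kz\,d\xi$, even conditionally on the complementary region. As $z<z_*$, the event
$$\mathcal N=\{N_B>n_*,\ \text{ or some particle in }B\text{ has }|p|>\ell\}$$
has probability $O(e^{-c\ell})$. Likewise,
$$\mathbb E_r1_{\mathcal O^c}\le Ce^{-c\ell}\quad\text{on }\{N_{B_r}\le n_*\}.\tag{16}$$

### 5.1 A small primitive

**Lemma 3** *There is a function $W$, vanishing off $\mathcal O$, such that $\nabla_{\xi_i}W=1_{\mathcal O}\,\omega_i'$ for the particles in $B$, and $\mathbb EW^2=o(\ell^{d+2})$.*

*Proof* By (C) and Fubini's theorem, for almost every $\eta$ the field $(x,p)\mapsto\omega'(p,\eta-x)$ is the gradient of a function $h(x,p;\eta)$. The gradient of $\bar h(x)=\int h\chi\,dm$ is stationary, square integrable and centred. Let $h_B$ be the mean of $\bar h$ over $B$. Then
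$$\mathbb E\int_B|\bar h-h_B|^2\,dx=o(\ell^{d+2}).$$
Indeed, mollifying at scale $\delta\ell$ changes $\bar h(x)$ by $O(\delta\ell)$ in $L^2(\nu)$, and the mollified gradient tends to $0$ in $L^2(\nu)$ by the ergodic theorem. Moreover, $\mathbb E\int|h-\bar h|^2dm\le C$ by (1).

Now fix the outside of $B$ and the number $N_B\le2n_*$. By (C), $\omega'$ has a primitive $W$ on the convex set $(B\times\mathbb R^d)^{N_B}$. It is symmetric, since a permutation, having finite order, cannot change it by a nonzero constant. As a function of $\xi_i$, it differs from $h(\xi_i;\eta\setminus\xi_i)$ by a constant.

Lemma 1(ii), applied to truncations of $W$, shows that $W$ is conditionally square integrable. We give it conditional mean zero. Then, by (2),
$$\mathbb EW^2\le2\,\mathbb E\sum_{x_i\in B}|h(\xi_i;\eta\setminus\xi_i)-h_B(\eta\setminus\xi_i)|^2\le2kz\,\mathbb E\int_{x\in B}|h-h_B|^2d\xi=o(\ell^{d+2}).\quad\diamond$$

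### 5.2 Localisation

The conditional law in $B$ has a density bounded above and below with respect to $\mathcal P$. So, by truncation and mollification, $W$ is the limit of functions $G$ for the squared norm
$$\mathbb EG^2+\mathbb E\sum_{x_i\in B}\big(\gamma_i^{-12}|\nabla_{x_i}G|^2+|\nabla_{p_i}G|^2\big).\tag{17}$$
Here $G$ is bounded, vanishes off $\mathcal O$, and, for fixed $N_B$ and outside configuration, is smooth with uniformly bounded gradient.

Fix such a $G$, and let $G_r=\mathbb E_rG$. By the Gibbs property, for a finite configuration $\eta$ in $B_r$,
$$G_r(\eta)=\frac{\int G(\eta+\zeta)\,e^{U(\zeta)-U(\eta+\zeta)}\,1_{\{N_{B_r}(\zeta)=0\}}\,\nu(d\zeta)}{\int e^{U(\zeta)-U(\eta+\zeta)}\,1_{\{N_{B_r}(\zeta)=0\}}\,\nu(d\zeta)} .$$
This expression is Lipschitz in $r$ and in the particles of $\eta$, and
$$\nabla_{p_i}G_r=\mathbb E_r\nabla_{p_i}G,\qquad\nabla_{x_i}G_r=\mathbb E_r\nabla_{x_i}G-\operatorname{Cov}_r(G,\nabla_{x_i}U).\tag{18}$$

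Let $\tau$ be smooth, with $0\le\tau'\le1$, $|\tau|\le2\ell^{d+2}$, and $\tau(u)=u$ for $|u|\le\ell^{d+2}$. Let $\chi_0$ be smooth, with $1_{B_1}\le\chi_0\le1_{B_2}$. Set
$$\chi_r=1_{\{N_{B_r}\le n_*\}}\prod_{|x_i|<r}\chi_0(p_i/\ell),\qquad H_r=\tau(G_r)\,\chi_r,\qquad F=\frac1\ell\int_\ell^{2\ell}H_r\,dr .$$
Each $H_r$ jumps when a particle crosses $\partial B_r$, but the average $F$ is a test function. Write $\Delta_i$ for the jump at $r=|x_i|$ of a function of $r$. Then
$$\nabla_{\xi_i}F=\frac1\ell\int_\ell^{2\ell}1_{\{|x_i|<r\}}\nabla_{\xi_i}H_r\,dr-\frac1\ell\,1_{\{\ell<|x_i|<2\ell\}}\,\Delta_iH\,\Big(\frac{x_i}{|x_i|},0\Big).$$

Insert this and (18) into (D). The main term is
$$\mathcal T(G)=\frac1\ell\int_\ell^{2\ell}\mathbb E\Big[\tau'(G_r)\chi_r\sum_{|x_i|<r}\big(w_i\cdot\mathbb E_r\nabla_{x_i}G-(q_i+a_iw_i)\cdot\mathbb E_r\nabla_{p_i}G\big)\Big]dr .$$

### 5.3 The remaining terms

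*Cut-off terms.* Gradients and jumps of $\chi_r$ vanish off $\mathcal N$. Their contribution is at most
$$\ell^C\,\mathbb E\Big[1_{\mathcal N}\sum_{x_i\in B}(\gamma_i^{-6}|q_i|+|w_i|)\Big].$$
By the Cauchy–Schwarz inequality this tends to $0$ as $\ell\to\infty$, uniformly in $G$.

*Particles crossing the sphere.* The process $r\mapsto G_r$ is a martingale, so $\mathbb E\sum_i|\Delta_iG|^2\le\mathbb EG^2$. Hence the jumps of $\tau(G_r)$ contribute at most
$$\ell^{-1}\Big(\mathbb E\sum_{x_i\in B}|w_i|^2\Big)^{1/2}\|G\|_2\le C\ell^{d/2-1}\|G\|_2 .$$

*Forces across the sphere.* The covariance in (18) vanishes unless $|x_i|>r-R$. Put $c_i=\mathbb E_rw_i$ and
$$Y_r=\sum_{r-R<|x_i|<r}c_i\cdot\nabla_{x_i}U .$$
The covariances contribute at most $\ell^{-1}\int_\ell^{2\ell}\mathbb E|\operatorname{Cov}_r(G,Y_r)|\,dr$.

By $(\mathcal H_3)$, adding a particle at $x\notin B_r$ changes $Y_r$ by at most $C(\sum|c_i|^2)^{1/2}$, the sum being over the particles of $B_r$ within distance $R$ of $x$. Lemma 1(i), in the complement of $B_r$, gives
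$$\mathbb E\operatorname{Var}_rY_r\le C\,\mathbb E\sum_{r-R<|x_i|<r}|c_i|^2\le C\ell^{d-1}.$$
Since $Y_r$ depends only on the particles in $B_{r+R}$, we may replace $G$ by $G_{r+R}-G_r$ in the covariance. By orthogonality of martingale increments,
$$\int_\ell^{2\ell}\mathbb E|G_{r+R}-G_r|^2dr\le R\,\mathbb EG^2 .$$
So this contribution is also at most $C\ell^{d/2-1}\|G\|_2$.

Altogether, $|\mathcal T(G)|\le C\ell^{d/2-1}\|G\|_2+o(1)$. For fixed $\ell$, the functional $\mathcal T$ is continuous for (17), because $\chi_r$ bounds the momenta. Letting $G\to W$ and using Lemma 3, we get
$$\mathcal T(W)=o(\ell^d).$$

### 5.4 Cancellation of the Hamiltonian term

In $\mathcal T(W)$ we have $\nabla_{\xi_i}W=1_{\mathcal O}\,\omega_i'$. By (16) and the conditional Cauchy–Schwarz inequality, dropping $1_{\mathcal O}$ costs $O(\ell^Ce^{-c\ell})$.

The factor $\tau'(W_r)\chi_r$ depends only on the particles in $B_r$. After conditioning, the $i$-th summand becomes
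$$\mathbb E_rw_i\cdot(\mathbb E_rq_i-e)-(\mathbb E_rq_i+a_i\mathbb E_rw_i)\cdot\mathbb E_rw_i .$$
The terms containing $q_i$ cancel. Therefore
$$\frac1\ell\int_\ell^{2\ell}\mathbb E\Big[\tau'(W_r)\chi_r\sum_{|x_i|<r}\big(e\cdot c_i+a_ic_i\cdot c_i\big)\Big]dr=o(\ell^d).$$

Approximate $w$ by bounded local functions, in the squared norm $\langle|w|^2+aw\cdot w\rangle$. These are unchanged by $\mathbb E_r$, except near $\partial B_r$. So we may replace $c_i$ by $w_i$ at cost $o(\ell^d)$.

By Lemma 3, $\tau'(W_r)\chi_r=1$ with probability tending to $1$, uniformly in $r$. By the $L^1$ ergodic theorem, $\ell^{-d}\sum_{x_i\in B}(|w_i|+a_iw_i\cdot w_i)$ is uniformly integrable. So this factor may be dropped too. What remains is
$$(e\cdot j+\mathcal E)\;\frac1\ell\int_\ell^{2\ell}|B_r|\,dr=o(\ell^d),$$
that is, $\mathcal E=-e\cdot j$. $\diamond$

## 6 Proof of Proposition 2

### 6.1 Three differential inequalities

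Write $[u]=\mathbb E\sum_iu_i$, drop the index $i$, and let $\nabla=\nabla_{p_i}$. Put $\Gamma(u,u')=\sum_la_l\nabla_{p_l}u\cdot\nabla_{p_l}u'$.

Define $\mathcal D$ by $f\,\mathcal Du=(\partial_s-\mathcal L^*)(fu)$, where $f$ is constant in the linearised setting. Then $\mathcal D(uu')=u\mathcal Du'+u'\mathcal Du-2\Gamma(u,u')$. So, for vectors $u,u'$ and a matrix weight $M(p_i)$,
$$\frac d{ds}[u\cdot Mu']=\Big[u\cdot(\mathcal LM)u'+\mathcal Du\cdot Mu'+u\cdot M\mathcal Du'-2\sum_{k,l}M_{kl}\Gamma(u^k,u'^l)\Big].\tag{19}$$

Differentiating the equation for $f$, or for $W$, gives
$$\mathcal Dq_i=g_i:=\sum_l\nabla_{x_i}\nabla_{x_l}U\,w_l,\qquad\mathcal Dw=-\nabla^2K\,q+r .$$
By $(\mathcal H_3)$, $[|g|^2]\le C[|w|^2]$. The term $r$ comes from the commutator
$$\partial_k\mathcal Sf-\mathcal S\partial_kf=e^{K}\operatorname{div}(e^{-K}\partial_ka\,\nabla f)-(\nabla^2K\,a\nabla f)_k .$$
So for any vector $Y$,
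$$[Y\cdot r]=-\Big[\sum_k\partial_ka\,\nabla Y^k\cdot w\Big]-[Y\cdot\nabla^2K\,aw].\tag{20}$$

We shall choose commuting positive weights $M_1,M_3$, and $M_2=(M_1M_3)^{1/2}$. Set
$$A_1=[w\cdot M_1w],\qquad A_2=[w\cdot M_2q],\qquad A_3=[q\cdot M_3q],$$
$$G_1=\Big[\sum(M_1)_{kl}\Gamma(w^k,w^l)\Big],\qquad G_3=\Big[\sum(M_3)_{kl}\Gamma(q^k,q^l)\Big].$$
We shall prove that, for every $\delta>0$,
$$\begin{aligned}A_1'&\le-G_1-cA_1+\delta(A_3+G_3)+C_\delta D,\\A_2'&\le-cA_3+C\big(A_1+D+\sqrt{DG_3}\big)+2\sqrt{G_1G_3},\\A_3'&\le-2G_3+C(A_1+A_3+D).\end{aligned}\tag{21}$$

This suffices. For small $\varepsilon$, the quantity $\mathcal A=A_1+\varepsilon A_2+\varepsilon^{3/2}A_3$ is nonnegative, because $A_2^2\le A_1A_3$. Use $2\varepsilon\sqrt{G_1G_3}\le G_1+\varepsilon^2G_3$, and take $\delta=\varepsilon^2$. For small $\varepsilon$ we obtain
$$\mathcal A'\le-c'(A_1+A_3)+C'D .$$
With the weights chosen below, $[\gamma^{-12}|q|^2+|w|^2]\le C(A_1+A_3+D)$ and $\mathcal A\le C[|q|^2+\gamma^2|w|^2]$. Integration in time then gives the proposition.

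### 6.2 The case $a\ge cI$

Take $M_1=\gamma^{-6}$, $M_2=\gamma^{-9}$, $M_3=\gamma^{-12}$. Then $A_1+[|w|^2]+[|g|^2]\le CD$.

By $(\mathcal H_1)$ and the bound on the forces, $|\mathcal L\gamma^{-n}|\le C\gamma^{-n}$. By (20), $|[Y\cdot r]|\le C[\gamma^2(|\nabla Y|+|Y|)|w|]$. Use this with $Y=\gamma^{-6}w$ and $Y=\gamma^{-9}q$, and recall that $\nabla^2K\ge c\gamma^{-3}I$. Then (19) gives
$$\begin{aligned}A_1'&\le-2G_1+C\big(D+\sqrt{DA_3}+\sqrt{DG_1}\big),\\A_2'&\le-cA_3+C\big(D+\sqrt{DA_3}+\sqrt{DG_3}\big)+2\sqrt{G_1G_3},\\A_3'&\le-2G_3+C(A_3+D).\end{aligned}$$
These imply (21).

### 6.3 The case (DH)

Here $D$ does not control $[|w|^2]$, because the transverse noise is weak at high momentum. Let $h=I+p\otimes p$, so that
$$a=h/\gamma,\qquad b=(d/\gamma-\beta)p,\qquad\nabla^2K=\beta\gamma^{-1}h^{-1}.$$
Take $M_1=h$, $M_2=\gamma^{-1}I$, $M_3=\gamma^{-2}h^{-1}$. Write $(\nabla Y)_{kl}=\partial_lY^k$, and set
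$$\hat w=h^{1/2}w,\quad\hat q=\gamma^{-1}h^{-1/2}q,\quad\hat W=h^{1/2}(\nabla w)h^{1/2},\quad\hat Q=\gamma^{-1}h^{-1/2}(\nabla q)h^{1/2}.$$
Then
$$A_1=[|\hat w|^2],\quad A_3=[|\hat q|^2],\quad D=[\gamma^{-1}|\hat w|^2],\quad[\gamma^{-1}|\hat W|^2]\le G_1,\quad[\gamma^{-1}|\hat Q|^2]\le G_3 .$$
We use repeatedly that $|h^{-1/2}p|\le1$ and $|h^{1/2}p|\le\gamma^2$.

*The commutator.* A direct computation gives
$$\sum_k\partial_ka\,\nabla Y^k\cdot w=\gamma^{-1}\big(\operatorname{div}Y\;p\cdot w+w\cdot(\nabla Y)p\big)-\gamma^{-2}\,p\cdot(\nabla Y)aw .$$
In absolute value this is at most $C\gamma^{-1}|h^{-1/2}(\nabla Y)h^{1/2}|\,|\hat w|$. The middle factor is at most $|\hat W|+C|\hat w|$ for $Y=hw$, and at most $|\hat Q|+|\hat q|$ for $Y=q/\gamma$. By (20),
$$|[hw\cdot r]|\le C\big(D+\sqrt{DG_1}\big),\qquad|[\gamma^{-1}q\cdot r]|\le C\sqrt{D(A_3+G_3)} .$$

*The weights.* We have $|\mathcal L\gamma^{-1}|\le C\gamma^{-1}$.

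For a fixed vector $q$, $q\cdot M_3q=\gamma^{-4}u$, where $u=\gamma^2|q|^2-(p\cdot q)^2$. The quantities $|\nabla u|$, $|p\cdot\nabla u|$ and $|h:\nabla^2u|$ are all at most $Cu$. So $\mathcal LM_3\le CM_3$.

As $M_3\le I$ and $[|g|^2]\le CA_1$, the last two lines of (21) now follow from (19).

Next,
$$w\cdot(\mathcal Lh)w=2aw\cdot w+2(d/\gamma-\beta)(p\cdot w)^2-2(\nabla_xU\cdot w)(p\cdot w),$$
whence
$$A_1'\le-2G_1-\beta A_1+C\big([|w|^2]+|A_2|+D+\sqrt{DG_1}\big).\tag{22}$$
It remains to show that $[|w|^2]$ and $A_2$ are of lower order.

Let $n=p/\gamma$. Integrating the divergence of $n\,u\,f\,e^{-\beta\gamma}$ gives, for any function $u$,
$$\beta[u]=[n\cdot\nabla u]+[(n\cdot w)u]+O\big([\gamma^{-1}|u|]\big).\tag{23}$$
Note that $|n\cdot w|\le\gamma^{-1}|\hat w|$. In the linearised setting the term $[(n\cdot w)u]$ is absent, and its estimates below are not needed.

*The term $[|w|^2]$.* Since $wf=\nabla f$, an integration by parts gives
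$$[\gamma^{-1}|w|^4]\le C\big[\gamma^{-1}|w|^2(|\nabla w|+|w|)\big].$$
Thus $[\gamma^{-1}|w|^4]\le C(G_1+D)$. Taking $u=|w|^2$ in (23), we find
$$[|w|^2]\le C\Big(\sqrt{DG_1}+\sqrt{D\,[\gamma^{-1}|w|^4]}+D\Big)\le C\big(D+\sqrt{DG_1}\big).\tag{24}$$

*The term $A_2$.* For $\Lambda\ge1$, let
$$\vartheta=\frac\gamma{\gamma+\Lambda},\qquad u=\vartheta\gamma^{-1}w\cdot q=\vartheta\,\hat w\cdot\hat q .$$
Since $1-\vartheta\le\sqrt{\Lambda/\gamma}$, we have $|A_2-[u]|\le\sqrt{\Lambda DA_3}$. Since $\vartheta\le\sqrt{\gamma/\Lambda}$,
$$|[n\cdot\nabla u]|+[\gamma^{-1}|u|]\le C\sqrt{D(A_3+G_3)}+\sqrt{G_1A_3/\Lambda}.$$
In the cubic term of (23), write $qf=\nabla_xf$ and integrate by parts in $x$. As $\partial_{x^k}w^l=\partial_{p^l}q^k$,
$$[(n\cdot w)u]=\big[\vartheta\gamma^{-1}\big((n\cdot w)(w\cdot\nabla_xU-\operatorname{tr}\nabla q)-w\cdot(\nabla q)n\big)\big].$$
Here $\operatorname{tr}\nabla q=\gamma\operatorname{tr}\hat Q$ and $|w\cdot(\nabla q)n|\le|\hat w||\hat Q|$. So this term is $O(D+\sqrt{DG_3})$.

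Choosing $\Lambda$ large, we obtain for every $\delta>0$
$$|A_2|\le\delta(G_1+A_3+G_3)+C_\delta D .$$
With (22) and (24), this gives the first line of (21). $\diamond$
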